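\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\m}{\mathfrak m}
\newcommand{\N}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Lens rigidity and the non-abelian X-ray transform with trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a compact manifold of dimension $\geq 3$ with strictly convex boundary and no conjugate points. Suppose that the boundary is connected and carries the fundamental group. We prove that, in every Gevrey class, the lens data determine the manifold up to isometry, and parallel transport along geodesics determines a connection and a Higgs field up to gauge. Nothing is assumed about the trapped set or the curvature, and the unknowns need not be close to each other. We also show that, on every closed manifold of dimension $\geq2$, the holonomies along closed geodesics fail to determine a unitary connection.
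\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold with strictly convex boundary and dimension $n\geq3$. Let $SM$ be its unit sphere bundle and $\p_+SM$ the set of inward unit vectors at $\p M$. A vector in $\p_+SM$ generates a geodesic of length $\tau_g\in[0,\infty]$. The \emph{lens data} consist of the induced metric on $\p M$, the function $\tau_g$, and the exit vector of each geodesic of finite length.

We ask whether these data determine $(M,g)$ when there are trapped geodesics. Such manifolds have no strictly convex function \cite[Lemma 2.1]{PSUZ}. In place of any dynamical hypothesis we assume:
\begin{equation}\label{top}
\p M\text{ is connected and }\pi_1(\p M)\to\pi_1(M)\text{ is onto.}
\end{equation}

Fix $\gamma>1$. A function is \emph{Gevrey} if locally $|\p^\alpha f|\leq B^{|\alpha|+1}|\alpha|!^\gamma$. A metric, smooth up to the boundary, is Gevrey if its coefficients are Gevrey in some Gevrey atlas of the interior. This class contains cutoff functions and is dense in $C^\infty$, so analytic continuation is not available. The main result is the following.

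\begin{thm}\label{thm:metric}
Let $(M,g)$ and $(M',g')$ be compact connected manifolds of dimension $\geq3$ with strictly convex boundaries and Gevrey metrics. Suppose that $(M,g)$ has no conjugate points and satisfies \eqref{top}. If the lens data agree under an identification of the boundaries, then this identification extends to an isometry $M\to M'$.
\end{thm}

Condition \eqref{top} holds whenever $M$ is a regular neighborhood of a complex of codimension at least two. Thus the theorem covers all three-dimensional handlebodies without conjugate points. Among these are truncated Schottky manifolds, whose trapped sets are fractal and whose convex cores typically have interior. It also covers disk bundles of rank $\geq2$ over closed manifolds, where the trapped set need not be hyperbolic. When $M$ is simply connected it is simple, and the statement reduces to Michel's problem \cite{Mi} for a pair of Gevrey metrics.

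The same method applies to a pair $(A,\Phi)$ formed by a $GL(N,\mathbb C)$-connection and a Higgs field on $M\times\mathbb C^N$. As in \cite{PSUZ}, solve $\dot U+(A(\dot\gamma)+\Phi)U=0$, $U(0)=\mathrm{id}$, along each geodesic of finite length, and let $C_{A,\Phi}$ be the final value.

\begin{thm}\label{thm:conn}
Let $(M,g)$ be as in Theorem \ref{thm:metric}. Let $(A,\Phi)$ and $(B,\Psi)$ be smooth pairs that are Gevrey in the interior. If $C_{A,\Phi}=C_{B,\Psi}$, then there is a smooth $\psi:M\to GL(N,\mathbb C)$ with $\psi|_{\p M}=\mathrm{id}$, $B=\psi^{-1}d\psi+\psi^{-1}A\psi$ and $\Psi=\psi^{-1}\Phi\psi$.
\end{thm}

The corresponding problem without boundary always has a negative answer.

\begin{thm}\label{thm:closed}
Every Riemannian manifold of dimension $\geq2$ carries a Hermitian bundle with two unitary connections that are not gauge equivalent, but have conjugate holonomies along every closed geodesic.
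\end{thm}

Ceki\'c and Lefeuvre \cite{CL} proved generic local uniqueness for this problem on Anosov manifolds. To our knowledge, earlier counterexamples were confined to even dimensions.

Let us compare Theorems \ref{thm:metric} and \ref{thm:conn} with earlier work. Boundary rigidity is known for simple surfaces \cite{PU}. In higher dimensions it is known for analytic pairs \cite{LSU}, generic pairs \cite{SU}, and nearly flat metrics \cite{BI}, among other cases. Stefanov, Uhlmann and Vasy \cite{SUV} proved lens rigidity under a convex foliation condition, and \cite{PSUZ} treats connections under such a condition. The condition can fail even on simple manifolds \cite{Am,La}. In the presence of trapping, Croke \cite{Cr} treated flat solid tori, and Guillarmou \cite{G} developed the theory for hyperbolic trapped sets. In that setting there are local rigidity results \cite{CGL}, and global results for surfaces \cite{EL} and for real-analytic metrics \cite{BGJ}. The last is the closest to Theorem \ref{thm:metric}; it needs analyticity and hyperbolicity, but not \eqref{top}. For connections, \cite{GPSU} allows trapping in negative curvature, and \cite{Zh} treats analytic and generic data on simple manifolds.

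Two restrictions remain. We do not reach $C^\infty$ metrics, so Michel's conjecture in the smooth category is not settled here. We also do not know whether \eqref{top} can be removed.

The proofs rest on a local result, Theorem \ref{thm:local}, which needs a single convex direction. It uses the fact that the equations are polynomial in the velocity, however irregular they are in the position. Several ideas come from elsewhere. Complex velocities are suggested by the transport twistor space \cite{BP}. Carleman weights in the velocity frequency appear in \cite{PS}, and partial analyticity was exploited for unique continuation in \cite{Ta}. The extension in Section \ref{sec:stab} is a quantitative relative of the theorem of Hanges and Treves \cite{HT}. The deformation of geodesics in Section \ref{sec:global} follows the analytic support theorems \cite{BQ,K,KS}.

Section \ref{sec:tools} collects analytic tools. Section \ref{sec:setting} states the local theorem and reduces it to a stability estimate, which is proved in Sections \ref{sec:an} and \ref{sec:stab}. Sections \ref{sec:global}, \ref{sec:conn} and \ref{sec:closed} prove the three theorems above.

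\section{Gevrey functions and Carleman estimates}\label{sec:tools}

\subsection{Interpolation}
Put $\|f\|_B=\sup_{\alpha,x}|\p^\alpha f(x)|/(B^{|\alpha|}|\alpha|!^\gamma)$. We use freely that the Gevrey class is preserved by products, compositions, inverses and flows.

\begin{lemma}\label{lem:int}
Suppose that $\|f\|_B\leq A$ and $\|f\|_{L^2}\leq\epsilon\leq A/2$ on a ball of radius $\varrho\leq1$ in $\R^m$. Then at the center
\[
|\p^\alpha f|\leq\epsilon\,\big[C(B+\varrho^{-1})(|\alpha|+\log(A/\epsilon))^\gamma\big]^{|\alpha|+m}.
\]
In particular, for fixed $B$ and $\varrho$, we have $\|f\|_{B'}\leq C(A\epsilon)^{1/2}$ on a smaller ball, for a fixed $B'$.
\end{lemma}

\begin{proof}
Multiply by a Gevrey cutoff. The Fourier transform is then bounded by $C\epsilon$, and also by $CA\exp(-c(|\xi|/(B+\varrho^{-1}))^{1/\gamma})$. Split the inversion integral where $|\xi|$ equals the quantity in square brackets.
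\end{proof}

From now on $H$ is a large parameter, and
\[
\tau=e^H,\qquad \m=\exp(-H^3).
\]
Constants $C,c>0$ do not depend on $H$. A function depending on $H$ is \emph{admissible} if $\|f\|_{\tau^C}\leq\exp(\tau^C)$. Derivatives of order $O(\tau)$ and products of $O(\tau)$ factors preserve admissibility. For admissible $f$ and $|\alpha|\leq\tau$, Lemma \ref{lem:int} gives
\begin{equation}\label{int}
|\p^\alpha f(x)|\leq\tau^{C(|\alpha|+1)}\big(\|f\|_{L^2(B(x,1/\tau))}+e^{-\tau^2}\big).
\end{equation}
If $k\leq\tau$ and $\varphi$ is bounded and Lipschitz, the weight $e^{k\varphi}$ varies by a bounded factor on $B(x,1/\tau)$. So weighted $L^2$ bounds, weighted pointwise bounds, and bounds for a fixed number of derivatives are interchangeable on slightly smaller sets. The cost is a factor $\tau^C$ and an error $e^{-\tau^2/2}$. We call this \emph{interpolation}.

We need two remarks on functions of one complex variable. First, suppose that $f$ is admissible on $|\zeta|<\varrho$, with $\varrho\in[\frac12,2]$, and that $|f|\leq a\leq 1$ and $|\bar\p f|\leq\epsilon$, where $e^{-\tau}\leq\epsilon\leq1$. By the Cauchy--Pompeiu formula, $f$ is within $C\epsilon$ of a holomorphic function. Applying \eqref{int} to the difference gives, for $k\leq\tau$,
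\begin{equation}\label{cauchy}
|\p_{\re\zeta}^kf(0)|/k!\leq a\varrho^{-k}+\tau^{C(k+1)}\epsilon.
\end{equation}
Second, suppose that $f$ is holomorphic and $O(\tau^C)$ on $|\zeta|\leq1+c$, and that its first $K$ Taylor coefficients are at most $\epsilon$. Then
\begin{equation}\label{trunc}
|f|\leq K\epsilon+\tau^C(1+c)^{-K}\quad\text{on }|\zeta|\leq1.
\end{equation}

\subsection{Carleman estimates}
We use the standard semiclassical calculus \cite{Zw}. Let $(x,\omega)$ have dual variables $(\xi,\zeta)$, and put $\|v\|_1=\|\langle hD_x\rangle v\|_{L^2}$.

\begin{lemma}\label{lem:carl}
Let $\mathcal P$ be a semiclassical differential operator of order at most one in $hD_x$, with scalar principal symbol $p$. Matrix terms of the same type and of size $O(h)$ are allowed. Let $Z$ be compact, and suppose that at a point $(x_0,\omega_0)$
\begin{equation}\label{br}
\{\re p,\im p\}+C_0|p|^2\geq c_0\langle\xi\rangle^2\quad\text{for all $\xi$ and all }\zeta\in Z.
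\end{equation}
Then there are a ball about this point and $\chi\in C_c^\infty$, equal to $1$ near $Z$, such that for $v$ supported in the ball
\[
\|\chi(hD_\omega)v\|_1\leq Ch^{-1/2}\|\mathcal Pv\|+Ch^{1/2}\|v\|_1.
\]
The ball and $\chi$ can be kept under $C^1$-small changes of the coefficients of $p$.
\end{lemma}

\begin{proof}
Both sides of \eqref{br} are polynomials of degree two in $\xi$, so \eqref{br} is stable under the stated changes and under small changes of $(x,\omega,\zeta)$. Cut $p$ off outside the region where it holds, and let $\mathcal P_1$ be the resulting operator, with symbol in $S(\langle\xi\rangle)$. Put $v_1=\chi(hD_\omega)v$. The symbol of $[\mathcal P_1^*,\mathcal P_1]$ is $2h\{\re p,\im p\}+O(h^2\langle\xi\rangle^2)$. G\aa rding's inequality gives
\[
(1+2C_0h)\|\mathcal P_1v_1\|^2\geq\big\langle([\mathcal P_1^*,\mathcal P_1]+2C_0h\mathcal P_1^*\mathcal P_1)v_1,v_1\big\rangle\geq c_0h\|v_1\|_1^2-Ch^2\|v\|_1^2.
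\]
Finally, $\|\mathcal P_1v_1\|\leq C\|\mathcal Pv\|+Ch\|v\|_1$.
\end{proof}

The validity of \eqref{br}, for some $C_0$ and $c_0$, is unaffected if $p$ is multiplied by a nonvanishing function of $(x,\omega,\zeta)$.

Let $d=n-1$. Our transport operators have the form
\begin{equation}\label{P}
P=\p_t+w\cdot\p_y+F\cdot\p_w+L,\qquad (t,y)\in\R\times\R^d,
\end{equation}
where the vector $F$ and the matrix $L$ are polynomials in $w$ of degree $\leq3$. Norms of $F$ refer to its coefficients. If $w=a+ib$ is complex, $\p_w$ means $\p_a$. We write $w=(w_1,w')$, and similarly for other vectors.

Let $T_k=\p_{w_1}^k/k!$ and $h=1/k$. Let $P^{(j)}$ be $P$ with its coefficients differentiated $j$ times in $w_1$. The Leibniz rule gives
\begin{equation}\label{inter}
P_hT_k=h^4(k+1)(k+2)(k+3)\,T_{k+3}P,\qquad P_h=h^4\sum_{j=0}^3\binom{k+3}{j}P^{(j)}\p_{w_1}^{3-j}.
\end{equation}
Let $\eta$ be dual to $\re w$. The principal symbol of $P_h$ is $(i\eta_1)^3$ times that of $hP$, evaluated at $w+e_1/(i\eta_1)$.

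\begin{lemma}\label{lem:hol}
Let $w=a+ib\in\mathbb C^d$, and consider either of the following cases:
\begin{enumerate}
\item[(i)] $\mathcal P=P_h$ and $\varphi_0=\log(b_1-e^t)$, near $(t,y,w)=(0,0,2ie_1)$;
\item[(ii)] $\mathcal P=hP$ and $\varphi_0=t^2-t$, near $(t,y,w)=(0,0,ie_1)$.
\end{enumerate}
There are $\delta_0>0$ and a ball $\mathcal B$ about the given point, depending only on $n$, with the following property. If $F$ and $\varphi-\varphi_0$ are at most $\delta_0$ in $C^2$, then for small $h$ and $v\in C_c^\infty(\mathcal B)$
\[
h^{1/2}\|e^{\varphi/h}v\|\leq C\|e^{\varphi/h}\mathcal Pv\|+C\sum_{|\alpha|\leq4}\|e^{\varphi/h}\p^\alpha\bar\p_wv\|.
\]
\end{lemma}

\begin{proof}
By stability it suffices to compute with $F=0$ and $\varphi=\varphi_0$. Let $(\xi_t,\xi,\eta,\nu)$ be dual to $(t,y,a,b)$. Put $\iota=1$ in case (i) and $\iota=0$ in case (ii). After conjugation by $e^{\varphi/h}$ and division by $(i\eta_1)^{3\iota}$, the symbol of $\mathcal P$ is
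\[
p=-\varphi_t+\iota\xi_1/\eta_1-b\cdot\xi+i(\xi_t+a\cdot\xi).
\]
The conjugated operators $h(\p_{a_j}+i\p_{b_j})$ have symbols $q_j=-\nu_j+i(\eta_j-\varphi_{b_j})$. They form an elliptic system in $(\eta,\nu)$ away from $Z=\{\nu=0,\ \eta=\iota e_1\}$. This controls $1-\chi$ in Lemma \ref{lem:carl}.

Add multiples of these operators to $\mathcal P$, so that $p$ becomes $p'=p+ic_1q_1-i\sum_{j\geq2}\xi_jq_j$, with $c_1$ constant. On $Z$, at the given point, $p'=1-\xi_1+i\xi_t$ and
\[
\{\re p',\im p'\}=\varphi_{tt}-2c_1\varphi_{tb_1}+c_1^2\varphi_{b_1b_1}-2c_1\xi_1-\iota\xi_1^2+2|\xi'|^2.
\]
In case (i) take $c_1=-2$. The bracket is then $-2+4\xi_1-\xi_1^2+2|\xi'|^2$, which equals $1+2|\xi'|^2$ at $\xi_1=1$. In case (ii) take $c_1=0$, which gives $2+2|\xi'|^2$. So \eqref{br} holds in both cases. Apply Lemma \ref{lem:carl} and absorb its last term.
\end{proof}

\section{Geometric setting for the inverse problem}\label{sec:setting}

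In local coordinates the geodesic vector field is $X=v\cdot\p_x-\Gamma(x)(v,v)\cdot\p_v$. Suppose that $(x,v)\mapsto(x+u_0,v+u_1)$ conjugates it to the geodesic field of a second connection $\tilde\Gamma$. Then
\begin{equation}\label{sysM}
Xu_0=u_1,\qquad Xu_1=\Gamma(x)(v,v)-\tilde\Gamma(x+u_0)(v+u_1,v+u_1).
\end{equation}
For two pairs we will meet the system
\begin{equation}\label{sysC}
\begin{split}
Xu_0+A(v)u_0-u_0B(v)+|v|^2(\Phi u_{-1}-u_{-1}\Psi)&=(B-A)(v),\\
Xu_{-1}+A(v)u_{-1}-u_{-1}B(v)+\Phi u_0-u_0\Psi&=\Psi-\Phi.
\end{split}
\end{equation}
In both systems $u_m$ is homogeneous of degree $m$ in $v$. We extend it by $u_m(x,-v)=(-1)^mu_m(x,v)$, which preserves the equations. On an affine chart of directions, each system takes the form
\begin{equation}\label{sys}
Pu=f+\N(u).
\end{equation}
Here $P$ is as in \eqref{P}, and $f$ is a polynomial in $w$ of degree $\leq2$ whose coefficients are those of $\Gamma-\tilde\Gamma$, or of $(B-A,\Psi-\Phi)$. The term $\N(u)=O(|u|^2)$ is Gevrey, and is polynomial in $w$ and $u_1$. It vanishes for \eqref{sysC}.

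Write $x=(r,z)$, $z=(z_1,z')$ and $v_0=\p_{z_1}$.

\begin{thm}\label{thm:local}
Let $u$ be a Gevrey solution of \eqref{sysM} or \eqref{sysC} near $(0,v_0)$, with Gevrey coefficients and $\Gamma^r(0)(v_0,v_0)>0$. Suppose that $u=0$ where $r<\kappa_0|x|^2$, for some $\kappa_0>0$, and that $u_0(x,v_0)=0$. Then $u=0$ near $(0,v_0)$.
\end{thm}

The condition on $\Gamma$ says that $r$ is strictly concave along geodesics near $(0,v_0)$. The condition $u_0(x,v_0)=0$ fixes the gauge.

We first use the chart $v=(w_1,1,w')$, with $t=z_1$ and $y=(r,z')$. Let $\Gamma_0$ be the constant connection whose only nonzero entry is $\Gamma^r_{z_1z_1}=2$. Its geodesics satisfy $\ddot r=-2$.

\begin{prop}\label{prop:stab}
There are $\delta,c_*>0$ and an open set $W\subset\{|w|<1\}$, depending only on $n$ and $\gamma$, such that for every $B$ the following holds when $H\geq H_0(B)$. On the set $-10<r<1$, $|z|<10$, $|w|<10$, assume that:
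\begin{enumerate}
\item $\|\Gamma-\Gamma_0\|_{C^3}\leq\delta$, and all coefficients have $\|\cdot\|_B\leq B$;
\item $Pu=f+\N(u)+\mathcal E$, where $\|\mathcal E\|_B\leq B$ and $|\mathcal E|\leq e^{-\tau}$;
\item $u$, $f$ and $\mathcal E$ vanish for $r\leq0$, and $u_0=0$ at $w=0$;
\item $\|u\|_B\leq\m$ and $\|f\|_B\leq\m$.
\end{enumerate}
Then the components of $u$ of degree $\leq0$ are at most $\exp(-\exp H^{1/3})$ for $|x|<c_*$, $w\in W$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\mu(s)$ be the supremum of the coefficients of $f$ on $\{r\leq s\}$. Since $f$ is Gevrey and vanishes for $r<\kappa_0|x|^2$, we have $\mu(s)\leq\exp(-s^{-c})$ for small $s$. By concavity, a geodesic near $(0,v_0)$ reaches $\{r<0\}$, in one of its two directions, without increasing $r$. Gronwall's inequality gives
\begin{equation}\label{gron}
|u(x,v)|\leq C\mu(r)\quad\text{near }(0,v_0).
\end{equation}
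So it suffices to show that $\mu(s)=0$ for some $s>0$.

Put $E(H)=\exp(-e^{2H})$. We claim that there is $c_1>0$ such that, for small $r_1\geq0$ and $\ell>0$, and for $H\geq\max(H_0,\log(1/\ell))$,
\begin{equation}\label{cycle}
\mu(r_1+\ell)\leq e^{-H^4},\quad \mu(r_1)\leq E(H)\quad\Longrightarrow\quad\mu(r_1+c_1\ell)\leq E(H^{1/4}).
\end{equation}
Fix $z^*$ near $0$ and rescale by
\[
r=r_1+\tfrac\ell2(\hat r-\tfrac{c_*}2),\qquad z_1=z_1^*+c'\sqrt\ell\,\hat z_1,\qquad z'=(z^*)'+\delta'\sqrt\ell\,\hat z'.
\]
With a suitable $c'$, the new $\Gamma$ differs from $\Gamma_0$ by $O(\delta'+\sqrt\ell/\delta')$. Fix $\delta'$ small. Then hypothesis (1) holds for all small $\ell$, with $B$ independent of $\ell$.

Rescaling multiplies $u$ and $f$ by at most $\ell^{-C}\leq e^{CH}$. By \eqref{gron} and Lemma \ref{lem:int}, hypothesis (4) holds. Multiply $u$ and $f$ by a Gevrey function of $\hat r$ that equals $0$ for $\hat r\leq0$ and $1$ for $\hat r\geq c_*/4$. The resulting error is supported in $r\leq r_1$, so (2) and (3) hold as well.

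Proposition \ref{prop:stab} and Lemma \ref{lem:int} now bound the components of degree $\leq0$, together with two derivatives. The equations, including $u_1=Xu_0$ in \eqref{sysM}, then bound $f$ on an open set of $w$. This bounds its coefficients for $c_*/2\leq\hat r\leq3c_*/4$ and $\hat z=0$, and proves \eqref{cycle}.

Let $s_j=\frac s2(1+2^{-j})$ and $\ell_j=s_j-s_{j+1}$. Starting from $\mu(0)=0$, at most $k_j=\lceil C2^j\rceil$ applications of \eqref{cycle} with $\ell=\ell_j$ reach the level $s_{j+1}$. Set
\[
L_j=e^{C_12^j}\log(1/s),\qquad H_j=L_j^{4^{k_j}}.
\]
For small $s$, it follows that $\mu(s_j)\leq\exp(-H_j^4)$ implies $\mu(s_{j+1})\leq E(L_j)$. If $C_1$ is large, then $2L_j\geq4^{k_{j+1}+1}\log L_{j+1}$ for all $j$, which means $E(L_j)\leq\exp(-H_{j+1}^4)$. The first parameter in this sequence is a fixed power of $\log(1/s)$, so the induction starts when $s$ is small. Hence $\mu(s/2)=0$.
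\end{proof}

\section{Analyticity in the velocity}\label{sec:an}

We begin the proof of Proposition \ref{prop:stab}. Replace $\N$ by its Taylor polynomial of degree $\lfloor\tau\rfloor$ in $u_0$. The coefficient of order $l$ is at most $(C\tau^\gamma)^l$, and $|u|\leq\m$. So the equation still holds with an admissible error $\mathcal E=O(e^{-\tau})$. Now $\N$ is a polynomial, and for complex arguments
\begin{equation}\label{quad}
|\N(u)|\leq\tau^C|u|^2,\quad|\p_u\N(u)|\leq\tau^C|u|\qquad\text{when }|u|\leq\tau^{-C}.
\end{equation}
This step is the reason that the method does not extend to $C^\infty$ metrics.

\begin{lemma}\label{lem:an}
If $\delta$ is small, then near $(x,w)=0$, for all real unit vectors $\vartheta$,
\[
|(\vartheta\cdot\p_w)^ku|/k!\leq\m^{1/2}C^k\qquad(k\leq\tau^{1/4}).
\]
The neighborhood and $C$ depend only on $n$ and $\gamma$.
\end{lemma}

\begin{proof}
\emph{Step 1: a point of equality.} Let $\omega(t,y,w)$ be the value of $(y,w)$ at time $0$ on the geodesic through $(t,y,w)$, and put $\varpi=\frac1{16}-|\omega|^2$. We work in the tube $\{|t|\leq1,\ \varpi>0\}$. There $u=0$ for $|t|\geq\frac34$, because $r<0$. Put $R_k=R+(k\tau^{-1/4})^{2\gamma}$, and consider the inequalities
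\begin{equation}\label{env}
|(\vartheta\cdot\p_w)^ku|/k!\leq\m^{1/2}\big(|\vartheta|R_ke^{-t^2/4}/\varpi\big)^k,\qquad k\geq0.
\end{equation}
We prove them for $R=R_0$, a large constant.

The left side is at most $\m(C|\vartheta|k^\gamma)^k$. Hence \eqref{env} is strict for $k\leq H^2$, for $k\geq\tau^{3/4}$, and near $\varpi=0$. It holds for all $k$ if $R$ is large enough. If it fails for $R_0$, then for some $R>R_0$ it holds everywhere, with equality at some $(t_*,y_*,w_*)$, some unit vector $\vartheta_*$, and some $k_*\in(H^2,\tau^{3/4})$.

\emph{Step 2: rescaling.} Let $(y_*(t),w_*(t))$ be the geodesic through this point. Let $\varpi_*$ be the value of $\varpi$ on it, and put $\sigma=\varpi_*/R_{k_*}$. Choose an orthogonal matrix $O$ with $Oe_1=\vartheta_*$. For $\theta\in\R^{d-1}$ put
\[
u^\theta(t,y,w)=u\big(t,\ y_*(t)+\sigma Oy,\ w_*(t)+\sigma O(w_1,w'+\theta w_1)\big).
\]
This solves an equation of the same type, whose operator is
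\[
\p_t+w_1\p_{y_1}+(w'+\theta w_1)\cdot\p_{y'}+F\cdot\p_w+L,\qquad\|F\|_{C^2}=O(\delta).
\]
Formula \eqref{inter} applies to it. From $\p_{\theta_j}u^\theta=w_1\p_{w_j}u^\theta$ we also obtain, with $h=1/k$,
\[
Q_jT_ku^\theta=0,\qquad Q_j=h^2(\p_{\theta_j}-w_1\p_{w_j})\p_{w_1}-(1+h)h\p_{w_j},\quad 2\leq j\leq d.
\]
Let $\varphi_1=\frac14t^2-\frac12\log(1+|\theta|^2)+\log(\varpi/\varpi_*)$. The last term is $O(1/R_0)$ in $C^2$. With $G=e^{6\gamma}$, \eqref{env} and \eqref{quad} give, for $k_*/2\leq k\leq3k_*$,
\begin{equation}\label{apr}
e^{k\varphi_1}|T_ku^\theta|\leq\m^{1/2}G^{|k-k_*|},\qquad e^{k\varphi_1}|T_k\N(u^\theta)|\leq\tau^C\m\,G^{|k-k_*|}.
\end{equation}
For the second bound, apply Cauchy's inequality to $\N$ evaluated on the Taylor polynomial of $u^\theta$ of degree $k$, using $R_j\leq R_k$ for $j\leq k$. The first bound is an equality for $k=k_*$ at the center $(t,y,w,\theta)=(t_*,0,0,0)$. Moreover $T_kf=0$, and $T_k\mathcal E=O(e^{-\tau/2})$ by \eqref{int}.

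\emph{Step 3: the Carleman estimate.} Let $(\xi_t,\xi,\eta,\nu)$ be dual to $(t,y,w,\theta)$. First take $F=0$ and omit the last term of $\varphi_1$. Conjugate by $e^{\varphi_1/h}$, and divide the symbols of $P_h$ and $Q_j$ by $(i\eta_1)^3$ and $i\eta_1$ respectively. Modulo $O(|\theta|^3)$ they become
\begin{align*}
p&=-\tfrac t2+(\xi_1+\theta\cdot\xi')/\eta_1+i(\xi_t+w\cdot\xi+w_1\theta\cdot\xi'),\\
q_j&=i\nu_j+\theta_j-iw_1\eta_j-\eta_j/\eta_1.
\end{align*}
Fix a large $\Lambda$. On $\frac1{2\Lambda}\leq|\eta_1|\leq2\Lambda$, at the center, the $q_j$ are elliptic in $(\eta',\nu)$ away from $Z=\{\eta'=\nu=0\}$. Adding $\sum_j h^2D_{w_1}D_{y_j}Q_j$ to $P_h$ replaces $p$ by $p'=p-\sum_j\xi_jq_j/\eta_1$. On $Z$, at the center,
\[
p'=-\frac{t_*}2+\frac{\xi_1}{\eta_1}+i\xi_t,\qquad\{\re p',\im p'\}=\frac12-\frac{\xi_1^2}{\eta_1^2}+\frac{|\xi'|^2}{\eta_1^2}.
\]
Since $t_*^2/4<1/2$, condition \eqref{br} holds.

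It persists for the actual operator and for the weight $\varphi=\varphi_1-\varepsilon|(t-t_*,y,w,\theta)|^2$, provided $\delta$, $\varepsilon$ and $1/R_0$ are small in terms of $\Lambda$. Let $\chi_0$ be a cutoff to a small ball, equal to $1$ near the center, on which $|\varphi|\leq1$ and $|\varphi_{w_1}|\leq1/\Lambda$. For $k_*/2\leq k\leq2k_*$ put
\[
v_k=\chi_0e^{k\varphi}T_ku^\theta,\qquad N_k=\|v_k\|_1,\qquad e_k=\tau^CG^{|k-k_*|}(e^{-ck_*}\m^{1/2}+\m).
\]
On $\operatorname{supp}d\chi_0$ we have $\varphi\leq\varphi_1-c$. By \eqref{apr} and interpolation, the source and all cutoff terms are therefore $O(e_k)$.

Let $\chi_1$ equal $1$ on $1/\Lambda\leq|\eta_1|\leq\Lambda$, with support in $\frac1{2\Lambda}\leq|\eta_1|\leq2\Lambda$. Lemma \ref{lem:carl} and the ellipticity of the $Q_j$ give
\[
\|\chi_1(hD_{w_1})v_k\|_1\leq Ch^{1/2}N_k+e_k.
\]

\emph{Step 4: conclusion.} We have $|\eta_1|(1-\chi_1)\leq\Lambda^{-1}(1+\eta_1^2)$. Also, for $j=1,2$, the function $(h\p_{w_1}-\varphi_{w_1})^jv_k$ equals $(1+O(h))e^{-j\varphi}v_{k+j}$ up to cutoff terms. For large $H$ it follows that
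\[
N_{k+1}\leq C_0\Lambda^{-1}(N_k+N_{k+2})+e_k,
\]
where $C_0$ is independent of $\Lambda$.

Choose $\Lambda=8C_0G$, and consider the maximum of $(2G)^{-|k-k_*|}N_k$ over $k_*/2\leq k\leq2k_*$. At an interior index we use the last inequality, and at an endpoint we use \eqref{apr}. In either case
\[
N_{k_*}\leq\tau^C(e^{-ck_*}\m^{1/2}+\m).
\]
By interpolation, a bound of the same form holds pointwise at the center. There the value is $\m^{1/2}$. This is impossible, since $k_*>H^2$.
\end{proof}

Let $U_0$ be the Taylor polynomial of $u$ in $w$ at $w=0$, of degree $\lfloor\tau^{1/4}\rfloor-1$. We use Lemma \ref{lem:an}, interpolation, and \eqref{trunc} along complex lines. They show that, on a fixed neighborhood of $0$ in $\R^n\times\mathbb C^d$,
\begin{equation}\label{U0}
|U_0|\leq C\m^{1/2},\qquad|PU_0-f-\N(U_0)|\leq\exp(-\tau^{1/5}).
\end{equation}
For real $w$ we also have $|U_0-u|\leq\exp(-\tau^{1/5})$.

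\section{Local stability}\label{sec:stab}

We now continue $U_0$ along complex lines through $v_0$, and then apply Liouville's theorem in quantitative form.

Fix small constants $\delta_1\ll\kappa\ll1$. Rescale $(r,z')$ relative to $z_1$, and then dilate. We may thus assume that \eqref{U0} holds for $|x|<\kappa^{-2}$, $|w|<10$, and that $\|\Gamma\|_{C^3}\leq\delta_1$.

We pass to the chart $v=(1,p)$, in which $w=(1/p_1,p'/p_1)$ and
\[
P=\p_r+p\cdot\p_z+F\cdot\p_p+L,\qquad F=O(\delta_1).
\]
A component of degree $m$ is multiplied by $p_1^m$. The direction $v_0$ lies at $p_1=\infty$, and $U_0$ is defined for $|p_1|\geq1$, $|p'|<5|p_1|$.

Call $U$ an \emph{$(a,K)$-solution} if it is admissible, vanishes for $r\leq0$, and satisfies
\[
|U|\leq a,\qquad|\bar\p_pU|+|PU-f-\N(U)|\leq e^{-K}.
\]
We always take $\m^{1/2}\leq a\leq\m^{1/3}$ and $\tau^{1/6}\leq K\leq\tau^{1/5}$.

\subsection{One step of the extension}

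\begin{lemma}\label{lem:cell}
There is $\delta_2>0$ with the following property. Let $P$ be as in \eqref{P}, with $\|F\|_{C^2}\leq\delta_2$. Let $U$ be admissible and satisfy the two bounds above on
\[
\{|t|,|y|,|w'|<1,\ |w_1|<4,\ \im w_1>e^{t+\delta_2}\}.
\]
Then, on a fixed neighborhood of $(0,0,2ie_1)$,
\[
|T_kU|\leq\tau^Ca(1+c)^{-k}\qquad(k\leq K/H^2).
\]
\end{lemma}

\begin{proof}
Let $\varrho$ be the radius of the ball $\mathcal B$ in Lemma \ref{lem:hol}(i), and let $\mathsf d$ be the distance to its center. Put $\varphi=\varphi_0+\varepsilon(\varrho^2/8-\mathsf d^2)$, with $\varepsilon$ small, and take $\delta_2\ll\varepsilon\varrho^2$. Define
\[
S_k=a+\max_{j\leq k}\sup_{\mathcal B}e^{j\varphi}|T_jU|.
\]
For $k\leq2K/H^2$, the derivatives of the two errors that occur below are $O(e^{-K/2})$, by \eqref{int}. By \eqref{cauchy}, $e^{k\varphi}|T_kU|\leq Ca$ where $\mathsf d\geq\varrho/2$, and $S_k\leq Ca$ for bounded $k$. Interpolation then gives $S_{k+1}\leq\tau^CS_k$.

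Suppose that $S_k\leq a^{3/4}$. As in \eqref{apr}, we have $e^{k\varphi}|T_{k+3}\N(U)|\leq\tau^CS_k^2$. Apply Lemma \ref{lem:hol}(i) to $\chi_0T_kU$, where $d\chi_0$ is supported in $2\varrho/3<\mathsf d<3\varrho/4$, and use \eqref{inter} and interpolation. This gives $S_k\leq\tau^C(a+S_k^2)$, and hence $S_k\leq2\tau^Ca$. It follows that $S_{k+1}\leq a^{3/4}$, so the induction continues. Finally, $\varphi\geq c>0$ near the center.
\end{proof}

\subsection{Approaching the real directions}

If $\im p_1>0$, write $p'=\alpha+\theta p_1$ with $\alpha,\theta$ real. Put
\[
\rho=r+\kappa^2|z|^2+|\alpha|^2+|\theta|^2,\qquad[p_1]=|\re p_1|+|\im p_1|.
\]

\begin{lemma}\label{lem:wedge}
For some $\sigma$ comparable to $e^{-\sqrt H/2}$, there is an $(\m^{1/3},\tau^{1/6})$-solution $U_+$ on
\[
\{r>-1,\ \rho<\tfrac12,\ |p_1|<20,\ \im p_1>\sigma/2\}.
\]
It satisfies $|U_+-U_0|\leq\exp(-\tau^{1/6})$ where $[p_1]\geq4$.
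\end{lemma}

\begin{proof}
For $\lambda\geq\lambda_0=10$ let
\[
\mathcal D_\lambda=\{r>-1,\ \rho<2,\ |p_1|<100,\ \im p_1>6e^{\lambda_0+\lambda(\rho-1)}\}.
\]
We construct $(a,K)$-solutions $U$ on $\mathcal D_\lambda$ such that $|U-U_0|\leq e^{-K}$ where $[p_1]\geq4$. On $\mathcal D_{\lambda_0}\cap\{r\geq0\}$ we have $\im p_1>6$, so we may start with $U_0$, extended by zero to $r<0$. We show that $\lambda$ can be increased by a fixed $\delta_3$, at the cost of replacing $(a,K)$ by $(\tau^Ca,K/H^3)$.

Let $(x_*,p_*)\in\mathcal D_{\lambda+\delta_3}$, with $r_*>-\frac12$ and $[p_{*1}]<6$. Then $\rho_*<1$. Put $\sigma_*=\im p_{*1}$. Let $(z_*(r),p_*(r))$ be the real geodesic with data $(z_*,\re p_*)$ at $r_*$. Introduce coordinates
\[
r=r_*+t/\lambda,\qquad z=z_*(r)+Sy/\lambda,\qquad p=p_*(r)+Sw,
\]
where $Se_1=\im p_*$ and $Se_j=(\kappa\sigma_*/\lambda)e_j$ for $j\geq2$. In these coordinates $P/\lambda$ has the form \eqref{P}, with $\|F\|_{C^2}=O(\delta_1/\kappa)$.

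On the set in Lemma \ref{lem:cell} we have
\[
\theta=\theta_*+\frac{\kappa\im w'}{\lambda\im w_1},\qquad\alpha=\alpha_*+O\Big(\frac{\kappa+\delta_1}\lambda\Big),\qquad z=z_*+O(1/\lambda).
\]
Thus $\lambda(\rho-\rho_*)=t+O(\kappa+\delta_1)$, while $\im p_1=\sigma_*\im w_1$. If $\kappa$, $\delta_1/\kappa$ and $\delta_3$ are small, this set lies in $\mathcal D_\lambda$, and Lemma \ref{lem:cell} applies. The point $p_*$ corresponds to $w=ie_1$.

Let $K'=\lfloor K/H^2\rfloor$, and for real $\vartheta$ define
\[
V(x,p,\vartheta;\zeta)=\sum_{k\leq K'}\frac{\zeta^k}{k!}(\vartheta\cdot\p_p)^kU(x,p),\qquad\tilde U(x,p)=V(x,p+i\im p,\im p;-i).
\]
At $(x_*,p_*+i\im p_*,\im p_*)$, Lemma \ref{lem:cell} and interpolation show that $V$ and its first derivatives are $O(\tau^Ca)$ for $|\zeta|\leq1+c/2$.

Hold $\vartheta$ fixed and substitute $V$ in the equation, with the coefficients evaluated at $p+\zeta\vartheta$. The error is a polynomial in $\zeta$ that is $O(\tau^C)$ on this disk. Its coefficients up to order $K'$ are Taylor coefficients of the error of $U$, so they are $O(e^{-K/2})$. By \eqref{trunc}, the error of $\tilde U$ is $O(\tau^Ce^{-cK'})$.

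For fixed $\vartheta$ we also have $\bar\p_pV=O(e^{-K/2})$. The dependence on $\vartheta$ telescopes:
\[
\p_{\vartheta_l}\big[V(x,p+i\vartheta,\vartheta;-i)\big]=\frac{i(-i)^{K'}}{K'!}\p_{p_l}(\vartheta\cdot\p_p)^{K'}U(x,p+i\vartheta)+O(e^{-K/2}).
\]
Hence $\bar\p_p\tilde U=O(\tau^Ce^{-cK'})$ as well.

Suppose that $[p_{*1}]\geq4$. At the base point $p_*+i\im p_*$, the Taylor coefficients of $U$ and $U_0$ differ by $O(e^{-K/2})$, by \eqref{int}. The disk $p_*+(i+\zeta)\im p_*$, $|\zeta|\leq1.1$, lies in $|p_1|>1$, where $U_0$ is holomorphic. Therefore $\tilde U-U_0=O(e^{-cK'})$ at $(x_*,p_*)$.

Choose a Gevrey cutoff $\chi(p_1)$ equal to $1$ for $[p_1]\leq5$ and supported in $[p_1]<6$. By \eqref{quad}, the function $\chi\tilde U+(1-\chi)U_0$, extended by zero to $r<0$, is the required solution on $\mathcal D_{\lambda+\delta_3}$.

After $O(\sqrt H)$ steps we reach $\lambda_1=\lambda_0+\sqrt H$. Throughout,
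\[
a\leq\tau^{C\sqrt H}\m^{1/2}\leq\m^{1/3},\qquad K\geq\tau^{1/5}H^{-C\sqrt H}\geq\tau^{1/6}.
\]
The constants $\tau^C$ are uniform along the iteration. Indeed, a step changes a bound $\|U\|_B\leq A$ into $\|U\|_{CB}\leq A(CBK^\gamma)^{K'}$, so all iterates satisfy $\|U\|_\tau\leq e^\tau$. Take $\sigma=12e^{\lambda_0-\lambda_1/2}$.
\end{proof}

The same argument gives a solution $U_-$ for $\im p_1<-\sigma/2$.

\subsection{Crossing the real directions}

\begin{proof}[End of the proof of Proposition \ref{prop:stab}]
Let $u_\R$ solve \eqref{sys} for real $|p|<20$ and $|x|<1$, with $u_\R=0$ for $r\leq0$. Here we use the original $\N$ and no error term. This is an ordinary differential equation along geodesics transversal to $\{r=0\}$. So $u_\R$ is Gevrey and $O(\m)$, and Lemma \ref{lem:int} gives $\|u_\R\|_{B'}\leq\m^{1/3}$. Gronwall's inequality gives $u_\R-u=O(e^{-\tau})$ for $7\leq|p_1|\leq9$, $|p'|\leq1$.

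Put $m=\lfloor\sigma^{-1/(2\gamma)}\rfloor$, so that $m\geq e^{c\sqrt H}$. Define
\[
u^\sharp(x,p)=\sum_{k\leq m}\frac{(i\im p\cdot\p_p)^ku_\R(x,\re p)}{k!},\qquad|\im p|<2\sigma.
\]
The $k$th term is at most $\m^{1/3}(C\sigma k^\gamma)^k\leq\m^{1/3}8^{-k}$. The computation used for $\tilde U$ shows that $\bar\p_pu^\sharp$ and the error of $u^\sharp$ in the equation are $O(e^{-m/2})$. By \eqref{int}, $u^\sharp-U_0=O(e^{-m/2})$ near $\re p_1=\pm8$.

Take a real geodesic $(z(r),p(r))$ with $z(0)$ and $p'(0)$ small and $|p_1(0)|\leq9$. Use the coordinates
\[
r=t,\qquad z=z(r)+\sigma y,\qquad p=p(r)+\sigma w,
\]
on a small ball about $(0,0,ie_1)$. Then $P$ has the form \eqref{P}, with $\|F\|_{C^2}=O(\delta_1)$. The difference $D=U_+-u^\sharp$ vanishes for $t\leq0$. By \eqref{quad},
\[
|PD|\leq|D|+Ce^{-m/2},\qquad|\bar\p_wD|\leq Ce^{-m/2}.
\]

Apply Lemma \ref{lem:hol}(ii) to $\chi_0D$, with $h=m^{-1/2}$ and $\varphi=t^2-t-\varepsilon|(y,w-ie_1)|^2$. The term $|D|$ is absorbed. For $t\geq0$ we have $\varphi\leq0$ on the support of $\chi_0$, and $\varphi\leq-c$ on that of $d\chi_0$. Thus $\|e^{\varphi/h}\chi_0D\|\leq e^{-c\sqrt m}$. By interpolation, $D=O(e^{-c\sqrt m})$ on a fixed smaller ball. The same argument applies to $U_-$, so
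\begin{equation}\label{cross}
U_\pm-u^\sharp=O(e^{-c\sqrt m})\quad\text{for }\im p_1=\pm\sigma,\ |\re p_1|\leq8,
\end{equation}
whenever $x$ and the real vector $p'$ lie in fixed small neighborhoods of $0$.

Fix such $x$ and $p'$, and fix $q\in[10,11]$. Cut the square $\mathcal Q=\{|\re p_1|,|\im p_1|\leq8\}$ along $\im p_1=\pm\sigma$. Apply Stokes' formula to $U_+$, $u^\sharp$ and $U_-$, each divided by $p_1-q$, on the three pieces. The interior sides cancel up to \eqref{cross}. On the outer sides each function is close to $U_0$. Hence
\[
\int_{\p\mathcal Q}\frac{U_0(x,p_1,p')}{p_1-q}\,dp_1=O(e^{-c\sqrt m}).
\]

A component of $U_0$ of degree $\leq0$ is holomorphic outside $\mathcal Q$ and vanishes at $p_1=\infty$. In degree $0$ this is the gauge condition $u_0(x,v_0)=0$. For such a component the integral equals $-2\pi iU_0(x,q,p')$. Since $c\sqrt m\gg\exp H^{1/3}$, and $U_0$ is close to $u$ at real points, the proposition follows. The choices of $\delta$, $c_*$ and $W$ involved only $n$ and $\gamma$.
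\end{proof}

\section{Proof of the global result for metrics}\label{sec:global}

Let $\widetilde M$ be the universal cover of $M$. Condition \eqref{top} says that $\p\widetilde M$ is connected. Since the boundary is strictly convex and there are no conjugate points, the Cartan--Hadamard argument joins any two points of $\widetilde M$ by a unique geodesic, depending smoothly on its endpoints. This has two consequences.
\begin{itemize}
\item The space $\mathcal G$ of oriented geodesics with both ends on $\p\widetilde M$ is $(\p\widetilde M\times\p\widetilde M)\setminus\mathrm{diag}$. It is connected.
\item Let $\mathcal U$ be the set of interior unit vectors whose backward geodesic reaches a boundary point $q$. It is parametrized by $(q,x)\in\p\widetilde M\times\operatorname{int}\widetilde M$.
\end{itemize}
Santal\'o's formula bounds the integral of $\tau_g$ over $\p_+SM$ by $\operatorname{Vol}(SM)$. Thus $\tau_g$ is finite almost everywhere, and the orbits belonging to $\mathcal G$ are dense in $\mathcal U$. This is all we use about trapping.

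We recall \cite[Theorem 1.1]{SUV}. In dimension $\geq3$, if two metrics have the same boundary distances near a boundary point that is strictly convex for both, then they are isometric near that point, by a map fixing the boundary. The lens data determine these local distances. The local isometries agree in boundary normal coordinates, so they define an isometry $\psi_0$ of collars. It is Gevrey in the interior, since it commutes with the exponential maps.

Define $\Theta:\mathcal U\to SM'$ by following a geodesic back to the boundary, and then following the corresponding $g'$-geodesic for the same time. This is possible because the travel times agree. The map $\Theta$ conjugates the flows. Over a thin collar it equals $d\psi_0$, because each geodesic there reaches the boundary quickly in one of its two directions, and the lens data agree. Hence $\Theta$ is Gevrey.

Call a point of $\mathcal U$ \emph{good} if $\Theta$ agrees near it with the differential of a local isometry. Call a geodesic good if all its tangent vectors are good.

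\begin{lemma}\label{lem:good}
Every geodesic in $\mathcal G$ is good.
\end{lemma}

\begin{proof}
The good geodesics form an open set, which contains the short ones. Suppose that it is not all of $\mathcal G$. Then some coordinate ball of good geodesics has on its boundary a geodesic $\gamma_0$ that is not good.

Let $\beta$ be a Gevrey defining function of this ball, negative inside. Regard $\beta$ as a first integral near the orbit of $\gamma_0$. Its vertical gradient $J(t)$ along $\gamma_0$ is a normal Jacobi field, and its horizontal gradient is $-J'(t)$. Since $d\beta\neq0$, the field $J$ is nontrivial, so it has at most one zero. Restrict $\gamma_0$ to a compact segment whose two ends lie in the collar and are not zeros of $J$.

Extend $\dot\gamma_0$ to a unit Gevrey vector field $V$. For small $\varepsilon$, let $V_1$ be the normalization of $V-\varepsilon\nabla_v\beta(x,V)$. Near the segment, put
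\[
\rho(x)=\beta(x,V_1(x)),\qquad\psi(x)=\pi'\Theta(x,V_1(x)),
\]
where $\pi'$ is the base projection. On $\{\rho<0\}$ the vector $V_1$ is good, so $\psi$ is a local isometry there. Near the ends, $\psi=\psi_0$. Along the segment,
\[
\rho(\gamma_0(t))=-\varepsilon|J(t)|^2(1+O(\varepsilon)).
\]

The identity $\Theta=d\psi$ propagates along geodesics in $\{\rho<0\}$. If $J$ has no zero on the segment, then $\gamma_0$ is good, a contradiction. Otherwise let $t_0$ be the zero, and put $(x_0,v_0)=(\gamma_0(t_0),\dot\gamma_0(t_0))$. Propagating from both ends shows that $\Theta=d\psi$ near $\dot\gamma_0(t)$ for each $t\neq t_0$.

At $x_0$ we have $\nabla\rho=-J'(t_0)\neq0$, and $\rho\circ\gamma_0$ has a nondegenerate maximum. So $\rho$ is strictly concave along nearby geodesics. A geodesic through $(x,v)$ near $(x_0,v_0)$, with $\rho(x)<0$, therefore remains in $\{\rho<0\}$ in one direction, until it is close to $\dot\gamma_0(t_0\pm t_1)$ for a fixed small $t_1>0$. Hence $\Theta=d\psi$ at all such $(x,v)$.

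Choose coordinates $(r,z)$ centered at $x_0$, with $v_0=\p_{z_1}$, in which $r$ equals $\rho$ plus a small positive definite quadratic form. Then $\Gamma^r(0)(v_0,v_0)>0$, and $\rho<0$ wherever $r<\kappa_0|x|^2$, for some $\kappa_0>0$. Extend $\Theta$ homogeneously, and put $\psi_1(x)=\pi'\Theta(x,\p_{z_1})$. This map equals $\psi$ on $\{\rho<0\}$, so by continuity it is a local diffeomorphism at $x_0$. Write
\[
d(\psi_1^{-1})\circ\Theta(x,v)=(x+u_0,v+u_1).
\]
Then $u$ solves \eqref{sysM}, where $\tilde\Gamma$ is the connection of $\psi_1^*g'$. It satisfies the hypotheses of Theorem \ref{thm:local}. So $\Theta=d\psi_1$ near $(x_0,v_0)$. Thus $d\psi_1$ preserves the lengths of an open set of vectors, and $\psi_1$ is an isometry. Hence $\gamma_0$ is good, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Regard $\pi'\Theta$ as a smooth function of $(q,x)$. By Lemma \ref{lem:good}, its derivative in $q$ vanishes on a dense set, and hence everywhere. Since $\p\widetilde M$ is connected, $\pi'\Theta=\psi(x)$ is independent of $q$.

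Differentiating along the flow gives $\Theta=d\psi$ on $\mathcal U$, which contains an open set of directions at every point. So $\psi$ is a local isometry. It is invariant under deck transformations, because $\Theta$ is. It therefore descends to a local isometry $M\to M'$ that equals $\psi_0$ on a collar and maps interior to interior. Such a map is a covering. It has one sheet over $\p M'$, so it is an isometry.
\end{proof}

\section{Nonlinear problem for connections and Higgs fields}\label{sec:conn}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Put $\mathcal A=A+\Phi$ and $\mathcal B=B+\Psi$. On $\mathcal U$ solve
\[
XU+\mathcal AU-U\mathcal B=0,\qquad U=\mathrm{id}\text{ on }\p_+S\widetilde M.
\]
The matrix $U$ is invertible. By hypothesis it also equals $\mathrm{id}$ at the exit of every geodesic in $\mathcal G$.

By \cite[Theorem 7.1]{PSUZ}, in dimension $\geq3$, pairs with equal scattering data are gauge equivalent near each strictly convex boundary point, by a gauge that is the identity on the boundary. As in Section \ref{sec:global}, $U$ equals this gauge over a thin collar. The gauge solves an ordinary differential equation with Gevrey coefficients along every interior curve, so it is Gevrey in the interior. Hence $U$ is Gevrey.

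Now call $(x,v)$ good if $U$ equals one function $\psi(x)$ near both $(x,v)$ and $(x,-v)$. Separating even and odd parts in the equation for $U$ then gives, near $x$,
\begin{equation}\label{gauge}
B=\psi^{-1}d\psi+\psi^{-1}A\psi,\qquad\Psi=\psi^{-1}\Phi\psi.
\end{equation}
Where \eqref{gauge} holds, the identity $U=\psi$ propagates along geodesics.

Repeat the proof of Lemma \ref{lem:good} with $\psi(x)=U(x,V_1(x))$. We arrive at a point $(x_0,v_0)$ such that $U=\psi$ near $(x_0,\pm v_0)$ wherever $\rho<0$. Regard $U$ as homogeneous of degree zero. Put $\psi_1(x)=\frac12(U(x,v_0)+U(x,-v_0))$, which is invertible near $x_0$. Replace $\mathcal A$ by its gauge transform under $\psi_1$, and $U$ by $\psi_1^{-1}U$. Then
\[
u_0=\frac{U(x,v)+U(x,-v)}2-\mathrm{id},\qquad u_{-1}=\frac{U(x,v)-U(x,-v)}{2|v|}
\]
solve \eqref{sysC} and satisfy the hypotheses of Theorem \ref{thm:local}. So $(x_0,v_0)$ is good.

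Thus every geodesic in $\mathcal G$ is good. As before, density and the connectedness of $\p\widetilde M$ show that $U=\psi(x)$ on $\mathcal U$, and that $\psi$ descends to $M$. Equation \eqref{gauge} holds on a dense set, and hence everywhere.
\end{proof}

\section{Closed geodesics}\label{sec:closed}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
For $c\in\R$, let $E_c$ be the complexification of $TM\oplus\R$, with the unitary connection
\[
\nabla^c_v(Y,s)=\big(\nabla_vY+csv,\ ds(v)-c\langle v,Y\rangle\big).
\]
Along a unit speed geodesic of length $\ell$, parallel transport acts on the normal bundle as the Levi-Civita connection does. It rotates the plane spanned by $(\dot\gamma,0)$ and $(0,1)$ through the angle $c\ell$.

On a closed geodesic, the traces $\chi_c$ of the holonomy therefore satisfy $\chi_c-\chi_0=2\cos c\ell-2$. The double angle formula gives
\[
(\chi_c-\chi_0)^2=(\chi_{2c}-\chi_0)-4(\chi_c-\chi_0).
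\]
Consequently the connections
\[
(E_c\otimes E_c)\oplus(E_0\otimes E_0)\oplus E_c^{\oplus4}\qquad\text{and}\qquad(E_c\otimes E_0)^{\oplus2}\oplus E_{2c}\oplus E_0^{\oplus3}
\]
have equal holonomy traces along every closed geodesic and all its iterates. Their holonomies are thus conjugate. Both connections live on the same Hermitian bundle.

Fix orthonormal vectors $Y_1,Y_2$ at a point. The curvature $F_c(Y_1,Y_2)$ of $E_c$ is the Riemann curvature operator plus $c^2$ times a unit infinitesimal rotation of their plane. It has trace zero, and
\[
\operatorname{tr}F_c(Y_1,Y_2)^2=b_0+b_1c^2-2c^4
\]
for some $b_0$ and $b_1$. The tensor product summands contribute equally to this gauge invariant for the two connections. The remaining summands give the difference
\[
4\operatorname{tr}F_c^2-\operatorname{tr}F_{2c}^2-3\operatorname{tr}F_0^2=24c^4.
\]
So the connections are not gauge equivalent when $c\neq0$.
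\end{proof}

\end{document}
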